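\documentclass[a4paper]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{\itshape Weak continuity under general differential constraints:\\
Murat's theorem without constant rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For sequences subject to a linear homogeneous differential constraint with constant coefficients in $\R^d$, Tartar found algebraic conditions which every weakly continuous nonlinearity must satisfy. Murat proved in 1981 that they are sufficient if the symbol has constant rank. We determine the dimensions in which this assumption can be removed from Murat's theorem. For $d\le4$ the conditions are sufficient for every constraint, both for polynomials of degree at most $p$ along sequences in $L^p$ and for smooth functions along uniformly bounded sequences. For every $d\ge5$ the $L^p$ statement is false, and for $d\ge6$ it is false even if the wave cone spans the state space. The proof applies a decomposition argument along the cones which carry a multilinear defect distribution, and removes the remainder by spectral synthesis. The case of uniformly bounded sequences for $d\ge5$ is left open.
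\end{abstract}

\section{Introduction}

The theory of compensated compactness of Murat and Tartar starts from the following question. Which nonlinear functions $F$ commute with weak limits of sequences $u_j$ when a linear differential expression $\A u_j$ is under control? The div-curl lemma and the weak continuity of Jacobians are the best known examples. Tartar \cite{Tartar79} derived necessary algebraic conditions on the derivatives of $F$, see \eqref{tartar}, and proved that they are sufficient for quadratic $F$. Murat \cite{Murat81} proved their sufficiency for all degrees, provided that the symbol of $\A$ has the same rank at all non-zero frequencies. The same assumption underlies the theory of $\A$-quasiconvexity of Fonseca and M\"uller \cite{FM}, and the treatment of operators of any order by Guerra and Rai\c{t}\u{a} \cite{GR1}.

Whether Murat's theorem needs the constant rank assumption has remained open. Beyond quadratic forms, results are available for particular systems. M\"uller \cite{Muller} and Lee, M\"uller and M\"uller \cite{LMM} treated the system associated with separate convexity, and Harris, Kirchheim and Lin \cite{HKL} treated triangular gradients. Joly, M\'etivier and Rauch \cite{JMR} studied products of three functions, each constrained by a planar vector field. Related lower semicontinuity problems are considered, under algebraic hypotheses on the operator, in \cite{HNR,CR}. Guerra and Rai\c{t}\u{a} \cite{GR2} showed that the projection estimate used in the classical proofs is equivalent to constant rank. They pointed out that no general theory exists for recovering the results of \cite{Murat81} without it.

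A decomposition resembling ours appears in the work of Kamotski and Smyshlyaev \cite{KS} on homogenization of linear systems with a degenerate stiff part. They first pass to a limit which retains the microscopic variable and lies exactly in the kernel of the stiff operator. Their decomposition assumption then bounds the distance to this kernel by the value of the operator. As a result, every functional vanishing on the kernel factors through the operator, which gives their generalized Weyl decomposition and identifies the limit. They also observe that for constant coefficients the assumption amounts to a constant rank condition.

We consider an operator which violates the assumption. Our limit object is a distribution $\Theta$ on the space of resonant frequencies $\xi_1+\dots+\xi_r=0$, annihilated by the symbol in each variable (Lemma \ref{limit}). It is a multilinear version of H-measures \cite{Tartar90,Gerard} and H-distributions \cite{AM}. A failure of weak continuity would give a non-zero scalar distribution $U=B\Theta$, where $B$ is a derivative of $F$. Near a generic point of the algebraic closure of its support, each frequency moves on a cone along which the symbol has constant rank. Projection onto its kernel then accounts for $B$ up to a remainder vanishing on these cones (Lemma \ref{weyl}).

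Since $\Theta$ need not be a measure, the remainder cannot simply be discarded. This is a problem of spectral synthesis, and it is where the dimension enters. If the cones are transversal, we solve it by a growth argument of the kind used by Herz \cite{Herz} and Domar \cite{Domar}. One borderline case needs the local smoothing estimate of Mockenhaupt, Seeger and Sogge \cite{MSS}. If the cones are tangent and $d\le4$, we show that the support of $U$ is covered by a family of linear spaces with at most two parameters (Lemma \ref{ruled}), and use orthogonality between these spaces.

This proves Murat's theorem for all operators in dimensions $d\le4$ (Theorem \ref{main}), which includes systems in three space variables and time. The restriction on the dimension is sharp (Theorem \ref{fail}). The counterexamples adapt Schwartz's example \cite{Schwartz} of the failure of spectral synthesis for the sphere. They rely on concentration, so they do not decide the question for uniformly bounded sequences in dimensions $d\ge5$.

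\section{Formulation}

\subsection{The weak continuity problem}

Let $\Omega\subset\R^d$ be open, and consider an operator and its symbol
\[
\A=\sum_{|\alpha|=k}A_\alpha\partial^\alpha,\qquad A(\xi)=\sum_{|\alpha|=k}A_\alpha\xi^\alpha,\qquad k\ge1,
\]
where the $A_\alpha$ are real matrices acting on $\R^n$. The wave cone is $\Lambda=\bigcup_{\xi\ne0}\ker A(\xi)$. We consider sequences such that, for some $2\le p<\infty$,
\begin{equation}\label{seqp}
u_j\rightharpoonup u\ \text{ in }L^p(\Omega;\R^n),\qquad \A(u_j-u)\to0\ \text{ in }W^{-k,p}_{\rm loc}(\Omega),
\end{equation}
or such that
\begin{equation}\label{seqinf}
u_j\overset{*}{\rightharpoonup}u\ \text{ in }L^\infty(\Omega;\R^n),\qquad \A(u_j-u)\to0\ \text{ in }W^{-k,2}_{\rm loc}(\Omega).
\end{equation}
A smooth function $F:\R^n\to\R$ is weakly continuous along a class of sequences if $F(u_j)\to F(u)$ in $\mathcal D'(\Omega)$ for each of them. Tartar's conditions are
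\begin{equation}\label{tartar}
\begin{gathered}
D^rF(z)[\lambda_1,\dots,\lambda_r]=0\quad\text{for all }z\in\R^n,\ r\ge2\text{ and }\lambda_i\in\ker A(\xi_i),\\
\text{whenever }\xi_1,\dots,\xi_r\in\R^d\setminus\{0\}\text{ are linearly dependent.}
\end{gathered}
\end{equation}

We recall why they are necessary. Differentiation in $z$ adds arbitrary further arguments, so it suffices to consider minimal dependent families. Rescale such a family so that $\sum\xi_i=0$. The fields $z+\sum t_i\lambda_i\cos(j\xi_i\cdot x)$ are annihilated by $\A$, so weak continuity forces the mean value of $F$ on them to be $F(z)$. The derivative $\partial_{t_1}\cdots\partial_{t_r}$ of this mean at $t=0$ is $2^{1-r}D^rF(z)[\lambda_1,\dots,\lambda_r]$.

By Murat's theorem we mean the converse statement: \eqref{tartar} implies weak continuity along \eqref{seqinf}, and also along \eqref{seqp} if $F$ is a polynomial of degree at most $p$. We impose no condition on the rank of $A(\xi)$. Replacing $A$ by $A^TA$ preserves the kernels and the hypotheses on the sequences, so in proving the theorem we may assume that $k$ is even.

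\subsection{Basic definitions and properties of multipliers}

For $\mu\in C_c^\infty(\R^d)$ write $\mu(D)y=\check\mu*y$, and set
\[
G_\mu y=\Big(\sum_{a\in\mathbb Z}|\mu(2^{-a}D)y|^2\Big)^{1/2},\qquad
M_\mu y=\sup_{a\in\mathbb Z}|\mu(2^{-a}D)y|,\qquad
[\mu]_L=\int|\check\mu(z)|\Big(1+\frac{|z|}L\Big)dz .
\]
Throughout, $L\ge2$ is a large parameter, and the constants $C$ do not depend on it.

\begin{lemma}\label{mult}
Let $1<p<\infty$ and $\ep>0$, and let all multipliers be supported in a fixed compact set $K$.

(i) $\|M_\mu y\|_p\le CL^\ep[\mu]_L\|y\|_p$. If $0\notin K$, the same bound holds for $G_\mu$.

(ii) Let $0\notin K$ and $p\ge2$. Suppose a family of $O(L^2)$ multipliers satisfies $\sum_\tau|\mu_\tau|^2\le C$ and $[\mu_\tau]_L\le CL^\gamma$, where $\gamma\ge0$. Then
\[
\Big(\sum_\tau\|G_{\mu_\tau}y\|_p^p\Big)^{1/p}\le CL^{\gamma(1-2/p)+\ep}\|y\|_p .
\]
\end{lemma}

\begin{proof}
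(i) This follows from the logarithmic bounds for shifted maximal and square functions, cf.\ \cite{Muscalu}, whose proof we recall. Take $\psi\in C_c^\infty$ equal to one on $K$, and vanishing near $0$ if $0\notin K$. The kernels $k_a(x)=2^{ad}\check\psi(2^ax-z)$ satisfy
\[
\sum_a\int_{|x|>2|h|}|k_a(x-h)-k_a(x)|\,dx\le C\sum_a\min\Big(2^a|h|,\,1,\,\frac{2+|z|}{2^a|h|}\Big)\le C\log(2+|z|).
\]
The map $y\mapsto(k_a*y)_a$ is bounded from $L^\infty$ to $L^\infty(\ell^\infty)$, uniformly in $z$. If $0\notin K$, it is also uniformly bounded from $L^2$ to $L^2(\ell^2)$. By the vector-valued Calder\'on--Zygmund theorem \cite[\S5.6]{Grafakos}, the corresponding norms on $L^p$ are at most $C\log(2+|z|)\le CL^\ep(1+|z|/L)$. Integration against $\check\mu(z)\,dz$ gives (i).

(ii) The map $y\mapsto(\mu_\tau(2^{-a}D)y)_{\tau,a}$ is bounded from $L^2$ to $\ell^2(L^2(\ell^2))$ by Plancherel's theorem. By (i), it has norm $O(L^{\gamma+\ep/2})$ from $L^q$ to $\ell^\infty(L^q(\ell^2))$ for any finite $q>p$. Interpolation gives the norm $O(L^{\theta(\gamma+\ep/2)})$ from $L^p$ to $\ell^s(L^p(\ell^2))$, where $1/p=(1-\theta)/2+\theta/q$ and $s=2/(1-\theta)$. As $q\to\infty$ we have $\theta\to1-2/p$ and $s\to p$. Take $q$ large and apply H\"older's inequality in $\tau$.
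\end{proof}

By a {\it cone at} $\zeta^0\ne0$ we mean a germ $Y$ of an analytic submanifold of $\R^d$ which is invariant under dilations close to the identity. At $\zeta^0=0$ we allow only $Y=\{0\}$. A cone is {\it flat} if it is the germ of a linear subspace, and {\it curved} otherwise. Put
\[
\rho(Y)=0\ \text{ if $Y$ is flat},\qquad \rho(Y)=\dim Y-1\ \text{ if $Y$ is curved}.
\]
For $d\le4$, a curved cone has dimension $2$ or $3$. Write $\zeta=(\zeta',\zeta'')$, with $\zeta'$ tangent and $\zeta''$ normal to $Y$ at $\zeta^0$. Then $Y$ is the zero set of its {\it defining function} $\nu(\zeta)=\zeta''-q(\zeta')$, where $q$ is homogeneous of degree one. For a flat cone, $q=0$.

\begin{lemma}\label{wave}
If $\psi\in C_c^\infty$ is supported near $\zeta^0$, then $[\psi e^{\ii s\cdot\nu}]_L\le CL^{\rho(Y)/2}$ for $|s|\le L$.
\end{lemma}

\begin{proof}
For flat $Y$ the kernel is a translate of $\check\psi$. For curved $Y$ we use the decomposition of \cite{SSS}. Split $\psi$ smoothly into $O(L^{\rho/2})$ sectors of aperture $L^{-1/2}$ in $\zeta'$. Consider the sector with axis $\theta$, and stretch the components of $\zeta'$ orthogonal to $\theta$ by $L^{1/2}$. By homogeneity, $s\cdot(q(\zeta')-Dq(\theta)\zeta')$ has bounded derivatives of all orders in the new variables. Hence the kernel of this piece has bounded $L^1$ norm, and decays rapidly beyond distance $L^{1/2}$ from a point of modulus $O(L)$. Now sum over the sectors.
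\end{proof}

We also use the following case of the local smoothing theorem of \cite{MSS}, rescaled to unit frequency. Let $\psi\in C_c^\infty(\R^2\setminus\{0\})$. Let $q$ be real, smooth and homogeneous of degree one near $\supp\psi$, with $D^2q\ne0$ there. Then for some $\sigma>0$,
\begin{equation}\label{smoothing}
\int_1^2\big\|e^{\ii tLq(D)}\psi(D)y\big\|_{L^4(\R^2)}^4\,dt\le CL^{1-\sigma}\|y\|_{L^4(\R^2)}^4 .
\end{equation}

\section{A priori estimates and the limit distribution}

\subsection{A priori estimates}

We first study a multilinear problem on $\R^d$. Let
\[
H=\{\xi=(\xi_1,\dots,\xi_r)\in(\R^d)^r:\ \xi_1+\dots+\xi_r=0\},\qquad \pi_i(\xi)=\xi_i .
\]
The following hypotheses are in force up to Theorem \ref{multilinear}.

\begin{assumption}\label{ass}
Let $d\le4$ and $2\le r\le4$. If $r\ge3$, put $p_i=r$ for all $i$. If $r=2$, let $2\le p_1<\infty$ and $1/p_1+1/p_2=1$. Let $A_1,\dots,A_r$ be real polynomial matrices, homogeneous of even degree $k\ge2$. Let $B$ be an $r$-linear form such that
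\begin{equation}\label{null}
B(\lambda_1,\dots,\lambda_r)=0\quad\text{whenever }\xi\in H\setminus\{0\}\text{ and }A_i(\xi_i)\lambda_i=0\text{ for all }i.
\end{equation}
Let $y^i_j$ be bounded sequences in $L^{p_i}(\R^d)$ with $A_i(D/|D|)y^i_j\to0$ in $L^{p_i}(\R^d)$.
\end{assumption}

In \eqref{null} some of the $\xi_i$ may vanish, and the corresponding $\lambda_i$ are then arbitrary. We aim to prove that $\int B(y^1_j,\dots,y^r_j)\,dx\to0$. By approximation we may take the $y_j^i$ to be Schwartz functions, and we may pass to subsequences.

For $m\in C_c^\infty(H\setminus\{0\})$ define
\[
\Theta_j(m)=\sum_{a\in\mathbb Z}\int_Hm(2^{-a}\xi)\,\hat y^1_j(\xi_1)\otimes\dots\otimes\hat y^r_j(\xi_r)\,d\xi .
\]
The measure on $H$ is normalized so that, for product symbols,
\begin{equation}\label{product}
\Theta_j(\mu_1\otimes\dots\otimes\mu_r)=\sum_a\int_{\R^d}\mu_1(2^{-a}D)y^1_j\otimes\dots\otimes\mu_r(2^{-a}D)y^r_j\,dx .
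\end{equation}
We regard $B$ as a linear functional on the complexified tensor product. A matrix with subscript $i$ acts on the $i$-th factor.

Given $\xi^0\in H\setminus\{0\}$, call an index $i$ {\it high} if $\xi_i^0\ne0$, and {\it low} otherwise. At least two indices are high. If each $\mu_i$ is supported near $\xi_i^0$, then \eqref{product} and H\"older's inequality give
\begin{equation}\label{apriori}
|\Theta_j(\mu_1\otimes\dots\otimes\mu_r)|\le\prod_{i\text{ high}}\|G_{\mu_i}y^i_j\|_{p_i}\prod_{i\text{ low}}\|M_{\mu_i}y^i_j\|_{p_i}.
\end{equation}
Let $\psi_i$ be cut-off functions with small supports, equal to one near $\xi_i^0$. By Fourier inversion on $H$, any $m$ supported sufficiently near $\xi^0$ is a superposition of product symbols:
\begin{equation}\label{superpos}
m(\xi)=\int_H\check m(z)\prod_ie^{-\ii z_i\cdot\xi_i}\psi_i(\xi_i)\,dz .
\end{equation}
By Lemma \ref{mult}(i) with $L=2$, such an $m$ satisfies the estimate of Coifman--Meyer type \cite{CM}
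\begin{equation}\label{cm}
|\Theta_j(m)|\le C\int_H|\check m(z)|(1+|z|)^r\,dz\ \prod_i\|y^i_j\|_{p_i}.
\end{equation}

\subsection{The limit distribution}

\begin{lemma}\label{limit}
Along a subsequence, $\Theta_j\to\Theta$ in $\mathcal D'(H\setminus\{0\})$, and
\begin{equation}\label{kernel}
A_i(\xi_i)\Theta=0,\qquad i=1,\dots,r.
\end{equation}
The support of $U:=B\Theta$ is invariant under $\xi\mapsto2\xi$. If $U=0$, then $\int B(y^1_j,\dots,y^r_j)\,dx\to0$ along this subsequence.
\end{lemma}

\begin{proof}
Compactness follows from \eqref{cm} and a partition of unity. The tensor $(A_i(\xi_i)\Theta_j)(m)$ is obtained from $\Theta_j(m|\xi_i|^k)$ by replacing $y^i_j$ with $A_i(D/|D|)y^i_j$. The symbol $m|\xi_i|^k$ is smooth because $k$ is even, so \eqref{cm} gives \eqref{kernel}. The invariance follows from $\Theta_j(m(2\,\cdot))=\Theta_j(m)$. Finally, if $\sum_am(2^{-a}\xi)=1$ on $H\setminus\{0\}$, then $B\Theta_j(m)=\int B(y^1_j,\dots,y^r_j)\,dx$.
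\end{proof}

The next lemma is our main tool for showing that $U$ vanishes.

\begin{lemma}\label{synth}
Let $\xi^0\in H\setminus\{0\}$. Let $I$ be a set of indices with $p_i\ge2$, and for $i\in I$ let $Y_i$ be a cone at $\xi_i^0$. List the scalar components of their defining functions, viewed as functions on $H$, as $\nu=(\nu_l)$. Suppose that near $\xi^0$ a distribution $W$ satisfies
\[
\supp W\subset\{\nu=0\},\qquad W=\sum_l\nu_l\,b_l\Theta ,
\]
with smooth matrices $b_l$. Then $W=0$ near $\xi^0$ in each of the following cases:

(a) $\beta:=\sum_{i\in I}\rho(Y_i)(1/2-1/p_i)<1$;

(b) $r=|I|=4$, all the $Y_i$ are curved and two-dimensional, and the graph function $q$ of $Y_1$ has $D^2q\ne0$ at the base point.
\end{lemma}

\begin{proof}
1. Let $\phi$ be a test function supported near $\xi^0$, and put
\[
P(s)=W(\phi e^{\ii s\cdot\nu}),\qquad h_l(s)=(b_l\Theta)(\phi e^{\ii s\cdot\nu}).
\]
The distribution $\phi W$ has finite order and is supported in $\{\nu=0\}$. So $\nu^\alpha\phi W=0$ for large $|\alpha|$, and $P$ is a polynomial. Also $P=-\ii\sum_l\partial_lh_l$. For any test function $g$ it follows that
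\begin{equation}\label{parts}
\int P(Ls)g(s)\,ds=\frac{\ii}L\sum_l\int h_l(Ls)\,\partial_lg(s)\,ds .
\end{equation}
The left side is a polynomial in $L$ with constant term $W(\phi)\int g$. It is therefore enough to find $g$ with $\int g\ne0$ for which the right side tends to zero as $L\to\infty$.

2. In case (a), expand $\phi b_l$ by \eqref{superpos} and apply \eqref{apriori}. For $|s|\le L$, Lemma \ref{wave} bounds $[\,\cdot\,]_L$ of the multiplier with index $i\in I$ by $C(1+|z|)L^{\rho(Y_i)/2}$. Use Lemma \ref{mult}(ii), with a single multiplier, for the curved cones, and Lemma \ref{mult}(i) for the other indices. Integration in $z$ gives $|h_l(s)|\le C_\ep(1+|s|)^{\beta+\ep}$ for every $\ep>0$. This suffices.

3. In case (b) all indices are high, and \eqref{product} gives
\[
|\Theta_j(\mu_1\otimes\dots\otimes\mu_4)|\le\prod_i\Big(\sum_a\|\mu_i(2^{-a}D)y^i_j\|_4^4\Big)^{1/4}.
\]
The translations in \eqref{superpos} do not change these norms. By Lemma \ref{wave} and interpolation between $L^2$ and $L^\infty$, each of the four multipliers has norm $O((1+|s|)^{1/4})$ on $L^4$. Moreover, $\sum_a\|\psi(2^{-a}D)y\|_4^4\le C\|y\|_4^4$ for $\psi\in C_c^\infty(\R^d\setminus\{0\})$. Hence $|h_l(s)|\le C(1+|s|)$.

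Let $s^1$ be the group of components of $s$ belonging to $Y_1$. If the support of $\psi_1$ is small, then $D^2(s^1\cdot q)\ne0$ on it for all $s$ in a non-empty open cone $\Gamma$. For fixed $s\in\Gamma$, apply \eqref{smoothing} to the first factor, in the two variables dual to $\zeta'$ and at each scale $2^{-a}$. The bounds are uniform in $j$, so Fatou's lemma gives
\[
\int_1^2|h_l(tLs)|\,dt=o(L),\qquad s\in\Gamma .
\]
By dominated convergence, $\int_K|h_l(Ls)|\,ds=o(L)$ for every compact $K\subset\Gamma$. It remains to take $g$ supported in $\Gamma$.
\end{proof}

\section{Generic points and related decomposition properties}

We suppose that $U\ne0$, and work towards a contradiction at a suitably chosen point of its support.

\subsection{The choice of a generic point}\label{generic}

We use three standard facts from real algebraic geometry \cite{BCR}. A semialgebraic set has the same dimension as its Zariski closure. A semialgebraic family of non-empty sets has a semialgebraic selection. Outside a semialgebraic subset of smaller dimension, a semialgebraic set is an analytic manifold and any given semialgebraic map on it is analytic.

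Let $X\subset H$ be the real Zariski closure of $\supp U$, and let $X_0$ be an irreducible component of $X$. By Lemma \ref{limit} the ideal of $X$ is homogeneous, so $X_0$ is invariant under dilations. The set $X_0\cap\supp U$ is Zariski dense in $X_0$. We can therefore choose
\begin{equation}\label{point}
\xi^0\in X_0\cap\supp U
\end{equation}
outside any prescribed semialgebraic subset of $X_0$ of smaller dimension. We choose it with the following four properties.

1. Near $\xi^0$, the set $X$ coincides with an analytic manifold $S\subset X_0$ of dimension $\dim X_0$. In particular, $U$ is supported in $S$ near $\xi^0$. We shrink $S$ about $\xi^0$ whenever necessary. It remains Zariski dense in $X_0$, so
\[
E:=\operatorname{span}\bigcup_i\pi_i(X_0)=\operatorname{span}\bigcup_i\pi_i(S).
\]
We put $E_\xi=\sum_i\pi_i(T_\xi S)\subset E$.

2. Each $\xi_i$ vanishes either everywhere or nowhere on $S$. The ranks of $A_i(\xi_i)$ are constant on $S$. So are the dimensions of $\pi_i(T_\xi S)$, $E_\xi$ and $\operatorname{span}(\xi_1,\dots,\xi_r)$, and the ranks of the differentials of the maps $\xi\mapsto\pi_i(T_\xi S)$. Consequently
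\[
Y_i:=\pi_i(S)
\]
is a cone at $\xi^0_i$ on which $A_i$ has constant rank. If it is curved, its graph function has $D^2q\ne0$ at the base point.

3. On the part of $X_0$ where $E_\xi$ is defined and differs from $E$, select a unit vector $\eta(\xi)\in E$ orthogonal to $E_\xi$. We take $\eta$ semialgebraic and constant on rays. If $E_{\xi^0}\ne E$, we require that $\eta$ be analytic on $S$ and that $d\eta$ have constant rank. We also require the spaces $\pi_i(\ker d\eta)$ and their sum to have constant dimensions.

4. Suppose that $d=4$ and that the Zariski closure of $\pi_i(X_0)$ has dimension three. Its ideal is prime of height one, hence generated by an irreducible polynomial $f_i$. The rational functions with denominators prime to $f_i$ form a principal ideal domain whose only prime is $f_i$. The Smith normal form gives
\begin{equation}\label{smith}
A_i=P_i\Delta_iQ_i .
\end{equation}
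Here $P_i,Q_i$ are invertible over this ring, and $\Delta_i$ is a rectangular diagonal matrix whose non-zero entries are non-negative powers of $f_i$. We require that $\nabla f_i(\xi_i^0)\ne0$ and that $P_i^{\pm1},Q_i^{\pm1}$ be regular at $\xi^0_i$. Then $Y_i=\{f_i=0\}$ locally. This covers every curved three-dimensional $Y_i$.

\subsection{The decomposition along the cones}

Along $Y_i$ we have the following frequency-wise analogue of the decomposition assumption and of the Weyl decomposition of \cite{KS}.

\begin{lemma}\label{weyl}
Near $\xi_i^0$ there are a smooth projection $\Pi_i$ and a smooth matrix $N_i$ such that
\begin{equation}\label{decomp}
\mathrm{Id}-\Pi_i=N_iA_i,\qquad A_i\Pi_i=0\ \text{ on }Y_i .
\end{equation}
With $\Pi(\xi)=\Pi_1(\xi_1)\otimes\dots\otimes\Pi_r(\xi_r)$, we have near $\xi^0$
\begin{equation}\label{remainder}
U=B\Pi\Theta,\qquad B\Pi=0\ \text{ on }R:=H\cap(Y_1\times\dots\times Y_r).
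\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi_i$ be the spectral projection of $A_i^TA_i$ for the group of eigenvalues which vanish at $\xi_i^0$. It is smooth near $\xi^0_i$, and $A_i^TA_i$ is invertible on the range of $\mathrm{Id}-\Pi_i$. Take $N_i=(A_i^TA_i)^{-1}(\mathrm{Id}-\Pi_i)A_i^T$. On $Y_i$ the rank is constant, so $\Pi_i$ projects onto $\ker A_i$ there. This proves \eqref{decomp}. Now \eqref{kernel} gives $\Theta=\Pi\Theta$, and \eqref{null} gives $B\Pi=0$ on $R$.
\end{proof}

For curved three-dimensional cones we separate the part of the kernel which persists off $Y_i$ from the part which exists only on $Y_i$.

\begin{lemma}\label{hyper}
If $Y_i$ is curved and three-dimensional, one can take $\Pi_i=\Pi_i'+\Pi_i''$ in \eqref{decomp}, where $\Pi_i',\Pi_i''$ are smooth projections and
\[
A_i\Pi_i'=0\ \text{ near }\xi_i^0,\qquad A_i\Pi_i''=0\ \text{ on }Y_i,\qquad f_i(\xi_i)\Pi_i''\Theta=0\ \text{ near }\xi^0 ,
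\]
provided that $p_i\ge2$.
\end{lemma}

\begin{proof}
In \eqref{smith}, let $J'$ be the coordinate projection corresponding to the zero columns of $\Delta_i$. Let $J''$ correspond to the columns containing a positive power of $f_i$. Put $\Pi_i'=Q_i^{-1}J'Q_i$ and $\Pi_i''=Q_i^{-1}J''Q_i$. Then \eqref{decomp} and the first two identities follow from \eqref{smith}.

For large $N$, the matrix $f_i^N\Pi_i''$ is a smooth left multiple of $A_i$. By \eqref{kernel}, $W=f_i(\xi_i)\Pi_i''\Theta$ is supported in $\{\xi_i\in Y_i\}$. Since $f_i$ is a non-vanishing multiple of the defining function of $Y_i$, Lemma \ref{synth}(a) applies with $I=\{i\}$ and $\beta=1-2/p_i$.
\end{proof}

\section{The weak continuity theorem}

We now show that $U$ vanishes near $\xi^0$, starting with the cases in which the cones meet cleanly.

\begin{lemma}\label{clean}
If exactly two indices are high, or if $E_{\xi^0}=E$, then $U=0$ near $\xi^0$.
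\end{lemma}

\begin{proof}
1. Suppose exactly two indices are high, and label them $1$ and $2$. In the coordinates $(\xi_1,\xi_3,\dots,\xi_r)$ on $H$, the manifold $S$ is given by $\xi_1\in Y_1$ and $\xi_3=\dots=\xi_r=0$. Since $B\Pi$ vanishes on $S$, it is a smooth linear combination of the corresponding defining functions. Lemma \ref{synth}(a) applies to $U$, with $I=\{1,3,\dots,r\}$ and $\beta\le1-2/p_1$. In particular, this settles $r=2$.

2. Suppose $r\ge3$ and $E_{\xi^0}=E$. For each curved three-dimensional $Y_i$, split $\Pi_i$ as in Lemma \ref{hyper}. Expanding the tensor product gives $U=\sum_cB\Pi^c\Theta$, where each $\Pi^c$ is a projection. Put $Y_i^c=\R^4$ if $\Pi^c$ contains the factor $\Pi_i'$, and $Y_i^c=Y_i$ otherwise. By \eqref{null}, $B\Pi^c$ vanishes on $R^c=H\cap\prod_iY_i^c$.

If a curved three-dimensional cone occurs, then $E=\R^4$. In all cases, therefore, addition is a submersion from $\prod_iY_i^c$ to $E$ at $\xi^0$. It follows that $R^c$ is a manifold whose tangent space is the common kernel in $H$ of the differentials of the defining functions $\nu_l$ of the $Y_i^c$. Some of these functions thus form a system of local equations for $R^c$ with independent differentials. Hence $B\Pi^c=\sum_l\nu_lb_l^c$ with smooth coefficients, and
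\[
B\Pi^c\Theta=\sum_l\nu_l\,b^c_l\,\Pi^c\Theta .
\]
By Lemma \ref{hyper}, the terms coming from curved three-dimensional cones are zero. So $U$ has the form required in Lemma \ref{synth}, with $I$ the set of indices for which $\rho(Y_i)\le1$. If $r=3$, then $\beta\le1/2$. If $r=4$, then either $\beta\le3/4$, or all four cones are curved and two-dimensional and case (b) applies.
\end{proof}

In the remaining case the cones have a common tangent hyperplane in $E$ at every point of $S$. For $d\le4$ this is very restrictive.

\begin{lemma}\label{ruled}
Suppose that at least three indices are high and that $E_{\xi^0}\ne E$. Then there are an analytic submersion $\tau:S\to\R^\kappa$ with $\kappa\le2$, analytic families of linear subspaces $C_i(\tau)\subset\R^d$, and a non-empty set $J$ of high indices, with the following properties.

(i) For each $i$, the map $\xi\mapsto(\tau(\xi),\xi_i)$ is a submersion from $S$ to $\{(\tau,\zeta):\zeta\in C_i(\tau)\}$.

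(ii) The spaces $\Sigma_\tau=H\cap\prod_iC_i(\tau)$ have constant dimension.

(iii) For $i\in J$ there is a smooth map $\tau_i$, defined near $\xi_i^0$, such that $\tau(\xi)=\tau_i(\xi_i)$ on $S$.

(iv) $\kappa(1-|J|/r)<1$.
\end{lemma}

\begin{proof}
1. Suppose first that all the $\xi_i$ are parallel on $S$. Let $J$ be the set of high indices, and assume $1\in J$. Let $\tau$ be local coordinates of the direction $\xi_1/|\xi_1|$ on the manifold of directions of $Y_1$. Then $\kappa=\dim Y_1-1\le2$, since $E_{\xi^0}\ne E$. Let $C_i(\tau)$ be the line with this direction for $i\in J$, and $\{0\}$ otherwise. Property (i) holds because $S$ is invariant under dilations, and (ii) and (iii) are immediate. Since $|J|\ge3$ and $r\le4$, the quantity in (iv) is at most $1/2$.

2. Suppose now that the $\xi_i$ span a space of dimension at least two. By definition, $\eta\cdot d\xi_i=0$ on $S$. Since $\xi\in T_\xi S$, we also have $\eta\cdot\xi_i=0$. Differentiating the latter identity gives
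\[
d\eta\cdot\xi_i=0,\qquad i=1,\dots,r.
\]
The unit vector $\eta$ is not constant, because the $Y_i$ span $E$. All the $\xi_i$ are orthogonal both to $\eta$ and to the range of $d\eta$, which is itself orthogonal to $\eta$. As $d\le4$, this forces $d=4$ and $\operatorname{rank}d\eta=1$. Let $\tau$ be a parameter on the curve $\eta(S)$, so that $\kappa=1$.

The fibre $S_\tau$ is invariant under dilations close to the identity. By the choice of $\xi^0$, its image $\pi_i(S_\tau)$ is a cone whose dimension does not depend on $\tau$. It lies in the two-dimensional plane orthogonal to $\eta(\tau)$ and $\eta'(\tau)$, and every cone in a plane is flat. So it is an open piece of the subspace $C_i(\tau)=\pi_i(\ker d\eta)$. This proves (i), and (ii) follows from item 3 of Section \ref{generic}.

We have $\dim Y_i-\dim C_i\in\{0,1\}$. If this difference were zero for all $i$, then all the $Y_i$ would be flat, and $E_{\xi^0}=E$. So it equals one for some $i$, which is necessarily high. For this $i$, the kernel of $\pi_i$ on $T_\xi S$ is contained in $\ker d\tau$. Hence $\tau$ factors locally through $\pi_i$. Taking $J=\{i\}$ gives (iii) and (iv).
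\end{proof}

\begin{lemma}\label{tangent}
Under the hypotheses of Lemma \ref{ruled}, $U=0$ near $\xi^0$.
\end{lemma}

\begin{proof}
1. By Lemma \ref{ruled}(i), for $\tau$ in a small ball $O$ about $\tau(\xi^0)$, the part of $C_i(\tau)$ in a fixed neighbourhood of $\xi_i^0$ lies in $Y_i$. For $i\in J$ we have $\tau_i=\tau$ on this part. Take the cut-offs $\psi_i$ supported inside these neighbourhoods, and let $\phi$ be a test function with sufficiently small support about $\xi^0$. By \eqref{remainder}, $\phi B\Pi$ vanishes on every $\Sigma_\tau$, $\tau\in O$.

Let $\tau$ run over the $O(L^\kappa)$ points of $O\cap L^{-1}\mathbb Z^\kappa$, ordered in any way. Let $\ell_\tau$ be the orthogonal projection of $H$ onto $\Sigma_\tau^\perp$. Put
\[
\chi_\tau(\xi)=\chi(L|\ell_\tau\xi|),\qquad m_\tau=\phi\,B\Pi\,\chi_\tau\prod_{\tau'<\tau}(1-\chi_{\tau'}),
\]
where $\chi\in C_c^\infty(\R)$ equals one on a large fixed interval about zero. Every $\xi\in S$ belongs to $\Sigma_{\tau(\xi)}$, and these spaces depend smoothly on $\tau$. Hence $\prod_\tau(1-\chi_\tau)=0$ near $S\cap\supp\phi$, and
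\begin{equation}\label{sum}
U(\phi)=\sum_\tau\langle\Theta,m_\tau\rangle .
\end{equation}
For large $L$ we also have
\begin{equation}\label{overlap}
i\in J,\quad\zeta\in\supp\psi_i,\quad\operatorname{dist}(\zeta,C_i(\tau))=O(1/L)\quad\Longrightarrow\quad|\tau_i(\zeta)-\tau|=O(1/L).
\end{equation}
So only the boundedly many factors with $|\tau'-\tau|=O(1/L)$ need be kept in $m_\tau$.

2. Consider the submultiplicative norm $\|m\|_*=\int_H(1+|z|/L)^r\,d|\check m|(z)$ on Fourier transforms of measures. By scaling, $\|\chi_\tau\|_*\le C$ and $\|\chi_\tau\,\ell_\tau\xi\|_*\le C/L$. Since $\phi B\Pi$ vanishes on $\Sigma_\tau$, Taylor's formula writes it as a linear combination of the components of $\ell_\tau\xi$, with coefficients bounded in $C_c^\infty$ uniformly in $\tau$. Therefore
\begin{equation}\label{small}
\|m_\tau\|_*\le C/L .
\end{equation}

3. For $i\notin J$ put $\mu_{i,\tau}=\psi_i$. For $i\in J$ put $\mu_{i,\tau}(\zeta)=\psi_i(\zeta)\,\tilde\chi(L\operatorname{dist}(\zeta,C_i(\tau)))$, where $\tilde\chi\in C_c^\infty(\R)$ equals one on an interval containing $\supp\chi$. The product of the $\mu_{i,\tau}(\xi_i)$ equals one on $\supp m_\tau$. So \eqref{superpos} holds for $m_\tau$ with $\mu_{i,\tau}$ in place of $\psi_i$. By \eqref{small}, there are points $z^\tau\in H$ such that
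\[
|\langle\Theta,m_\tau\rangle|\le\frac CL\,|\Theta(\tilde\mu_{1,\tau}\otimes\dots\otimes\tilde\mu_{r,\tau})|,\qquad
\tilde\mu_{i,\tau}(\zeta)=\frac{e^{-\ii z_i^\tau\cdot\zeta}}{1+|z^\tau|/L}\,\mu_{i,\tau}(\zeta).
\]
Here $[\tilde\mu_{i,\tau}]_L\le C$ for all $i$. By \eqref{overlap}, $\sum_\tau|\tilde\mu_{i,\tau}|^2\le C$ for $i\in J$.

Recall that $p_i=r$. Apply \eqref{apriori} and H\"older's inequality in $\tau$. Use Lemma \ref{mult}(ii) with $\gamma=0$ for $i\in J$, and Lemma \ref{mult}(i) for $i\notin J$. Then \eqref{sum} gives
\[
|U(\phi)|\le C_\ep L^{-1+\kappa(1-|J|/r)+r\ep}.
\]
By Lemma \ref{ruled}(iv), the exponent is negative for small $\ep$. Let $L\to\infty$.
\end{proof}

Lemmas \ref{clean} and \ref{tangent} cover all cases and contradict \eqref{point}. Thus $U=0$. Since the argument applies to any subsequence, Lemma \ref{limit} gives the following.

\begin{theorem}\label{multilinear}
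Under Assumption \ref{ass}, $\int_{\R^d}B(y_j^1,\dots,y_j^r)\,dx\to0$.
\end{theorem}

We can now prove the main result.

\begin{theorem}\label{main}
Let $d\le4$, let $\A$ be any homogeneous operator with constant coefficients, and let $F:\R^n\to\R$ be smooth.

(i) If $2\le p<\infty$ and $F$ is a polynomial of degree at most $p$, then $F$ is weakly continuous along \eqref{seqp} if and only if \eqref{tartar} holds.

(ii) $F$ is weakly continuous along \eqref{seqinf} if and only if \eqref{tartar} holds.
\end{theorem}

\begin{proof}
Necessity was recalled in Section 2. Assume \eqref{tartar}, take $k$ even, and put $v_j=u_j-u$.

1. Let $\varphi\in C_c^\infty(\Omega)$. We claim that, in case (i),
\begin{equation}\label{local}
A(D/|D|)(\varphi v_j)\to0\ \text{ in }L^q(\R^d),\qquad 2\le q\le p .
\end{equation}
By Leibniz's rule and compact embedding, $\A(\varphi v_j)\to0$ in $W^{-k,q}(\R^d)$. Let $\psi\in C_c^\infty$ equal one near zero. Mikhlin's theorem gives \eqref{local} for the part $(1-\psi(D))(\varphi v_j)$. The other part $\psi(D)(\varphi v_j)$ tends to zero in $L^q$, because $v\mapsto\psi(D)(\varphi v)$ is compact. This proves the claim. In case (ii) it holds for $q=2$, and hence for every finite $q\ge2$ by interpolation. In that case we set $p=4$ below.

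2. Let $e\in\R^n$ be orthogonal to $\Lambda$. Apply Theorem \ref{multilinear} with $r=2$, $p_1=p$ and
\[
A_1=A,\quad A_2=0,\quad B(\lambda,t)=(e\cdot\lambda)t,\quad y_j^1=\varphi v_j,\quad y_j^2=|e\cdot y_j^1|^{p-2}\,e\cdot y_j^1 .
\]
It gives $e\cdot\varphi v_j\to0$ in $L^p$. So, if $v_j'$ is the orthogonal projection of $v_j$ onto $\operatorname{span}\Lambda$, then
\begin{equation}\label{strong}
v_j-v_j'\to0\ \text{ in }L^p_{\rm loc}(\Omega).
\end{equation}

3. Let $1\le r\le p$, and let $B$ belong to the linear span $\mathcal B_r$ of the forms $D^rF(z)$, $z\in\R^n$. We claim that
\begin{equation}\label{forms}
B(v_j,\dots,v_j)\to0\ \text{ in }\mathcal D'(\Omega).
\end{equation}
For $r=1$ this is the weak convergence of $v_j$. For $r\ge5$, any $r$ vectors in $\R^d$ are dependent. Then $B$ vanishes on $(\operatorname{span}\Lambda)^r$, and \eqref{forms} follows from \eqref{strong}.

Let $2\le r\le4$ and $\xi\in H\setminus\{0\}$. Apply \eqref{tartar} to the non-zero $\xi_i$, and differentiate in $z$ in the directions of the remaining $\lambda_i$. This gives \eqref{null} with $A_i=A$. Now use Theorem \ref{multilinear} with $y_j^1=\varphi v_j$ and $y_j^i=\tilde\varphi v_j$ for $i\ge2$, where $\tilde\varphi\in C_c^\infty(\Omega)$ equals one on $\supp\varphi$. This proves \eqref{forms}.

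4. In case (i), Taylor's formula writes $F(u_j)-F(u)$ as a finite sum of terms $c(u)B(v_j,\dots,v_j)$. Here $B\in\mathcal B_r$, $r\ge1$, and $c$ is a polynomial of degree at most $p-r$. If $r=p$, then $c$ is constant and \eqref{forms} applies. If $r<p$, then \eqref{forms} holds weakly in $L^{p/r}$, while $c(u)\in L^{p/(p-r)}_{\rm loc}$. This proves (i).

In case (ii), \eqref{strong} gives $F(u_j)-F(u+v_j')\to0$ in $L^1_{\rm loc}$. The Taylor expansion of $F(u+v_j')$ about $u$ stops at order four, since $D^5F$ vanishes on $(\operatorname{span}\Lambda)^5$. Its coefficients are bounded functions of $x$. By \eqref{strong} and \eqref{forms}, each term of positive order tends to zero weakly-$*$ in $L^\infty$.
\end{proof}

\section{Failure in higher dimensions}

The dimension was used in bounding $\beta$ in Lemmas \ref{hyper} and \ref{clean}, and in Lemma \ref{ruled}. We now show that Theorem \ref{main}(i) does not extend beyond $d=4$.

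Suppose that $F$ is a homogeneous polynomial of degree $p\ge2$, and that
\begin{equation}\label{profile}
u\in L^p(\R^d;\R^n),\qquad\A u=0,\qquad\int_{\R^d}F(u)\,dx\ne0 .
\end{equation}
Then $u_j(x)=j^{d/p}u(jx)$ tends weakly to zero in $L^p$ and satisfies $\A u_j=0$. However, $F(u_j)$ tends to a non-zero multiple of the Dirac mass. So it suffices to arrange \eqref{profile} together with \eqref{tartar}.

Let $d\ge5$, regard $x_2$ as time, and put
\[
q(\xi)=\xi_2^2-\sum_{l\ne2}\xi_l^2,\qquad\square=q(\partial).
\]
In this section, subscripts on $\xi$ denote coordinates. By a {\it wave} for a quadratic form of this signature we mean a function whose Fourier transform is a non-zero, non-negative, even, smooth density on the null cone, with compact support away from the origin. Waves are real. A wave $v$ for $q$ and its derivatives are bounded in $L^2(\R^{d-1})$ at each time, and are $O(|x_2|^{-(d-2)/2})$ by stationary phase. By interpolation, their spatial $L^p$ norms are $O((1+|x_2|)^{-(d-2)(1/2-1/p)})$. Hence $g=\frac12x_2\partial_2v$ satisfies
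\begin{equation}\label{resonant}
\square v=0,\quad\square g=\partial_2^2v,\qquad v,g\in W^{1,p}(\R^d)\ \text{ for }p>\frac{2(d-1)}{d-4}.
\end{equation}
As in \cite{Schwartz}, $\hat g$ involves a transversal derivative of a surface measure. By a linear change of variables, waves for other forms of the same signature also belong to these $L^p$ spaces.

\medskip
1. {\it A first-order system for $d\ge5$.} For $w\in\R^d$ write $\operatorname{div}_qw=\partial_2w_2-\sum_{l\ne2}\partial_lw_l$. Consider the system for $u=(u',u'')\in\R^d\times\R^d$ given by
\[
\operatorname{curl}u'=\operatorname{curl}u''=0,\qquad\operatorname{div}_qu''=0,\qquad\operatorname{div}_qu'=\partial_2u_2'' .
\]
For $\xi\ne0$, the kernel of the symbol consists of the pairs $(\alpha\xi,\beta\xi)$ with $\beta q(\xi)=0$ and $\alpha q(\xi)=\beta\xi_2^2$. Since $\xi_2\ne0$ when $q(\xi)=0$, we always have $\beta=0$. So $F(u)=(u_2'')^{10}$ satisfies \eqref{tartar}. By \eqref{resonant}, $u=(\nabla g,\nabla v)$ satisfies \eqref{profile} with $p=10$.

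\medskip
2. {\it A system with spanning wave cone for $d\ge6$.} The wave cone of the first example does not span the state space, as is assumed for instance in \cite{GR1}. To meet this assumption, choose an integer $p$ with
\[
\frac{2(d-1)}{d-4}<p\le d .
\]
Then $p\ge3$. One can always take $p=6$, and one can take $p=3$ if $d\ge11$. Fix $0<\gamma<1/d$, and put $q_i(\xi)=\gamma^2\xi_i^2-\sum_{l\ne i}\xi_l^2$ for $2\le i\le p$. For scalar unknowns $u=(g,v,w_2,\dots,w_p)$, consider the third-order system
\[
\partial_l(\square g-\partial_2^2v)=\partial_l\square v=0\quad(l\ne1),\qquad\nabla q_i(\partial)w_i=0\quad(2\le i\le p),
\]
and let $F(u)=v\,w_2\cdots w_p$.

In the kernel of the symbol, $g$ and $v$ are arbitrary if $\xi\in\R e_1$, and $v=0$ otherwise. The component $w_i$ is arbitrary if $q_i(\xi)=0$, and zero otherwise. So the wave cone spans. The polynomial $F$ is linear in each variable. Therefore a derivative in \eqref{tartar} can be non-zero only if the frequencies belong to distinct sets among $\R e_1,\{q_2=0\},\dots,\{q_p=0\}$. After scaling, such frequencies lie within distance $\gamma$ of distinct basis vectors, so they are independent. Thus \eqref{tartar} holds.

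Take $\zeta^i=e_i+\gamma e_1$ for $3\le i\le p$, and $\zeta^2=t(e_2+\gamma e_1)$. Then $q_i(\zeta^i)=0$. Their sum $\zeta$ satisfies
\[
q(\zeta)=t^2-(p-2)-\gamma^2(t+p-2)^2,
\]
and we choose $t>0$ so that this is zero. Let $w_i$ be a wave for $q_i$ whose density is positive at $\pm\zeta^i$ and supported near these points. The tangent hyperplanes to the cones at $\zeta^2$ and $\zeta^3$ are distinct, so addition is a submersion on the product of the supports. It follows that the Fourier transform of $w_2\cdots w_p$ is a non-negative function in $C_c^\infty(\R^d)$, positive at $\pm\zeta$. Let $v$ be a wave for $q$ with positive density at $\pm\zeta$, and let $g$ be as in \eqref{resonant}. Then $\int v\,w_2\cdots w_p\,dx>0$, and \eqref{profile} holds.

\medskip
We summarize the two examples.

\begin{theorem}\label{fail}
For every $d\ge5$ there are a first-order operator $\A$, a homogeneous polynomial $F$ of degree $p$ satisfying \eqref{tartar}, and smooth fields $u_j\rightharpoonup0$ in $L^p(\R^d)$, such that $\A u_j=0$ and $F(u_j)\to c\,\delta_0$ in $\mathcal D'(\R^d)$ with $c\ne0$. For every $d\ge6$ there is such an example with a third-order operator whose wave cone spans $\R^n$.
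\end{theorem}

By Theorems \ref{main} and \ref{fail}, Murat's theorem holds for all homogeneous operators with constant coefficients if and only if $d\le4$. Two narrower questions are not answered here. We do not know whether the theorem holds for $d=5$ when the wave cone spans. We also do not know whether, for $d\ge5$, conditions \eqref{tartar} suffice along uniformly bounded sequences, where the concentration used above is impossible. For the second question, the main obstacle to the present method is the lack of a substitute for Lemma \ref{ruled}.

\end{document}
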